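\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\newtheorem{problem}{Problem}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ss}{\mathcal{S}}

\title[Short reducing curves and Andrews--Curtis moves]{Short reducing curves in Heegaard surfaces and a polynomial bound on Andrews--Curtis moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group presentation is thickenable if its 2-complex embeds in a 3-manifold. Thickenable balanced presentations of the trivial group are known to satisfy the Andrews--Curtis conjecture, and Lackenby asked for a bound on the number of moves.

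We show that, for each fixed number of generators, the number of moves is at most polynomial in the length of the presentation. No stabilizations or changes of generators are used, and every cancellation counts as a move. This follows from a quantitative form of the theorems of Haken and Waldhausen. Given a genus $g$ Heegaard diagram with $n$ crossings of any closed orientable 3-manifold, the same splitting has a diagram which displays the prime decomposition and meets the given diagram in at most $n^{C(g)}$ points. For $S^3$ the new diagram is standard.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $M=V\cup_\Sigma W$ be a genus $g$ Heegaard splitting of a closed orientable 3-manifold. A \emph{cut system} of $V$ is a set of $g$ disjoint curves in $\Sigma$ bounding disks that cut $V$ into a ball. Transverse cut systems $\alpha$ of $V$ and $\beta$ of $W$ form a \emph{Heegaard diagram} $(\Sigma;\alpha,\beta)$, whose \emph{crossings} are the points of $\alpha\cap\beta$. The diagram is \emph{standard} if its curves can be numbered so that $|\alpha_i\cap\beta_j|=\delta_{ij}$. A \emph{reducing curve} is an essential simple closed curve in $\Sigma$ which bounds a disk in each of $V$ and $W$.

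Haken \cite{H68} proved that a reducing curve exists if $M$ is reducible, and Waldhausen \cite{W68} proved that one exists if $M=S^3$ and $g\geq2$. Their theorems do not say how long this curve must be when it is drawn on a given diagram. In genus two, a diagram of $S^3$ can be simplified monotonically by surgery along waves \cite{HOT80}. The same was expected in every genus \cite{W36,VKF74}, but there are counterexamples from genus three on \cite{VK77,O79}. Our main result is that, in every genus, curves of polynomial length are enough.

\begin{thm}\label{main}
For each $g$ there is a constant $C$ with the following property. Let $(\Sigma;\alpha,\beta)$ be a diagram with at most $n$ crossings, $n\geq2$, of a genus $g$ Heegaard splitting $V\cup_\Sigma W$ of a closed orientable 3-manifold $M$. Then there are cut systems $\alpha'$ of $V$ and $\beta'$ of $W$ such that:
\begin{enumerate}
\item the curves of $\alpha$, $\beta$, $\alpha'$ and $\beta'$ cross one another at most $n^C$ times;
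\item $(\Sigma;\alpha',\beta')$ is a connected sum of diagrams, each of which either has genus one and no bigons, or represents an irreducible manifold other than $S^3$.
\end{enumerate}
In particular, if $M=S^3$ then $(\Sigma;\alpha',\beta')$ is standard.
\end{thm}

To state the main consequence, let $\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle$ be a balanced presentation. Its \emph{length} is the sum of the lengths of the words $r_i$. As in \cite{L26}, an \emph{Andrews--Curtis move} is one of the following:
\begin{enumerate}
\item[(0)] insert or delete $x_jx_j^{-1}$ or $x_j^{-1}x_j$ in a relator;
\item[(1)] replace $r_i$ by $r_i^{-1}$;
\item[(2)] replace $r_i$ by $r_ir_j$ or $r_jr_i$, where $j\neq i$;
\item[(3)] replace $r_i$ by $x_jr_ix_j^{-1}$ or $x_j^{-1}r_ix_j$.
\end{enumerate}
The presentation is \emph{thickenable} if its 2-complex embeds in a 3-manifold.

\begin{thm}\label{AC}
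For each $g$ there is a constant $C$ such that every thickenable balanced presentation of the trivial group with $g$ generators and length at most $n$, $n\geq 2$, can be converted to $\langle x_1,\dots,x_g\mid x_1,\dots,x_g\rangle$ by at most $n^C$ Andrews--Curtis moves.
\end{thm}

\begin{proof}
The 2-complex is contractible, so by the Poincar\'e conjecture \cite{P02} a regular neighborhood of it is a ball. This ball is made of one 0-handle, $g$ 1-handles, and $g$ 2-handles whose attaching curves spell the relators. Hence the presentation is read from a genus $g$ diagram $(\Sigma;\alpha,\beta)$ of $S^3$ with at most $n$ crossings. Theorem~\ref{main} gives a standard diagram of the same splitting which crosses this one polynomially often. Lemma~\ref{moves} below turns it into the required sequence of moves.
\end{proof}

The Andrews--Curtis conjecture \cite{AC65} asserts that every balanced presentation of the trivial group can be trivialized by these moves. It holds for thickenable presentations by work of Guo \cite{G16} and Lackenby \cite{L26}. Their argument rests on Waldhausen's theorem and gives no estimate, and Lackenby raised the following problem at the end of \cite{L26}.

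\begin{problem}\label{problem}
Bound the number of Andrews--Curtis moves needed to trivialize a thickenable balanced presentation of the trivial group.
\end{problem}

When stabilizations are allowed, he obtained the bound $2^{2^{cn^2}}$ with $c=2\cdot10^6$. Without thickenability there is no bound by a tower of exponentials of fixed height, even for a fixed number of generators and for presentations which can be trivialized; see Bridson \cite{B15} and Lishak \cite{L17}. Theorem~\ref{AC} answers Problem~\ref{problem} with a polynomial bound for each fixed number of generators. At least $(n-g)/2$ moves are needed for a presentation of length $n$, because no move removes more than two letters. We do not estimate the exponent $C$, and we do not obtain a bound which is polynomial in $g$ and $n$ together.

It is important that Theorem~\ref{main} bounds intersection numbers, and not only a number of handle slides. A slide of $\alpha$ changes the generators and may double their lengths as words in the original ones. So a polynomial number of slides leads, by itself, only to an exponential number of the moves (0)--(3).

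The proof has two parts. First we find a \emph{weak} reducing pair of polynomial length, by intersecting normal spheres or disks with a sweep-out by Heegaard surfaces. For $S^3$ this uses the method of Rubinstein and Scharlemann \cite{RS96}, in the way that Rieck \cite{R07} used it to reprove Waldhausen's theorem. It also needs a maximal system of normal spheres. King \cite{K01} found such a system of weight $2^{O(t^2)}$ in a triangulation with $t$ tetrahedra, which is too large for our purpose. We charge the growth in weight caused by each new sphere to the tetrahedra that it uses for the first time, and we show that a power of a Dehn twist is charged only a bounded number of times. In the second part we iterate weak reductions, following Casson and Gordon \cite{CG87} and Scharlemann and Thompson \cite{ST94}. The point there is that disks found in a compressed surface can be lifted to $\Sigma$ at polynomial cost.

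Section~\ref{prelim} collects the tools. Weak reducing pairs are found in Section~\ref{reducible} when the manifold is reducible or $\partial$-reducible, and in Section~\ref{sphere} when it is $S^3$. Section~\ref{final} deduces Theorem~\ref{main}.

\section{Preliminaries}\label{prelim}

The number $g$ is fixed throughout. We always take $N\geq2$, and $\poly(N)$ denotes a quantity bounded by $N^C$. Here $C$, like the constants in $O(\cdot)$, depends only on $g$. A \emph{multicurve} is a finite union of disjoint simple closed curves. The \emph{size} of a graph is its number of vertices and edges, and a family of curves in general position is regarded as a graph.

A graph $G$ of size $N$ in a surface of genus at most $g$ extends to a cell decomposition with $O(N)$ cells. Following the dual graph, we can join given points by an arc or a tree which crosses $G$ only $O(N)$ times. This can also be done inside any component of the complement of a subgraph. We use this without further comment.

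\begin{defn}[\textbf{Weak reducing pair}]
For a multicurve $a$ in a compact surface $S$, let $C(S,a)$ be $S\times I$ with 2-handles attached along $a\times\{0\}$. If $S$ is closed and connected, let $M(S;a,b)$ be obtained by gluing $C(S,a)$ to $C(S,b)$ along $S=S\times\{1\}$ and capping all boundary spheres with balls. Then $S$ splits $M(S;a,b)$ into two compression bodies. A \emph{weak reducing pair} consists of disjoint essential curves $D,E\subset S$, possibly parallel, which bound disks in $C(S,a)$ and $C(S,b)$ respectively.
\end{defn}

Fix one closed hyperbolic surface of each genus at least two. The \emph{length} of a multicurve in it is the sum of the lengths of the geodesics homotopic to its essential components.

\begin{lem}\label{length}
Let $G$ be a graph of size at most $N$ in a closed orientable surface $S$ of genus $h$, where $2\leq h\leq g$. Then $S$ can be identified with the fixed hyperbolic surface so that every multicurve contained in $G$ has length $O(N)$, and every multicurve of essential curves of length $L$ is isotopic to one crossing $G$ only $O(LN)$ times.
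\end{lem}

\begin{proof}
Extend $G$ to a cell decomposition. A spanning tree of the dual graph, together with $2h$ suitable further edges, gives a rose which cuts $S$ into a polygon and crosses $G$ only $O(N)$ times. There are finitely many such roses up to homeomorphism, so we may identify $S$ with the fixed surface in such a way that the rose belongs to a fixed finite list. This proves the first assertion. A multicurve of length $L$ can be made to cross the rose $O(L)$ times. Pushing its arcs close to the boundary of the polygon proves the second.
\end{proof}

A diagram $(\Sigma;\alpha,\beta)$ determines a presentation, with generators dual to $\alpha$ and with relators spelled by $\beta$.

\begin{lem}\label{moves}
Let $(\Sigma;\alpha,\beta)$ and $(\Sigma;\alpha',\beta')$ be diagrams of the same splitting, with the second one standard, and let $\alpha\cup\beta\cup\alpha'\cup\beta'$ have size at most $N$. Then the presentation determined by $(\Sigma;\alpha,\beta)$ can be trivialized by $\poly(N)$ Andrews--Curtis moves.
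\end{lem}

\begin{proof}
All words will be read with respect to $\alpha$. An \emph{exchange} replaces one curve of a cut system by a disjoint curve so as to give another cut system of the same handlebody. Choose disks in $W$ bounded by $\beta$ and $\beta'$ which meet only in arcs. Surger a disk of $\beta$ along an outermost subdisk of a disk of $\beta'$. One of the two resulting curves can be exchanged for the old one. This lowers $|\beta\cap\beta'|$ and raises $|\beta\cap\alpha|$ by at most $N$. Once the two systems are disjoint, at most $g$ more exchanges lead to $\beta'$, because any $g$ homologically independent curves of their union form a cut system. So $O(N)$ exchanges lead from $\beta$ to $\beta'$, through systems which meet $\alpha$ in $O(N^2)$ points.

In an exchange, the old curve, the new curve and at most $2g-2$ parallel copies of the other curves bound a planar surface. Cut this surface into a disk along arcs crossing $\alpha$ only $O(N^2)$ times. This writes the new relator as a product of boundedly many conjugates of the old relators and their inverses. The replaced relator occurs exactly once, and the conjugating words have length $O(N^2)$. Hence an exchange costs $\poly(N)$ moves.

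Join the curves of $\beta'$ to a base point by arcs which miss $\alpha'$ and cross $\alpha$ only $O(N)$ times. Since $(\Sigma;\alpha',\beta')$ is standard, the resulting loops are a basis of $\pi_1(V)$. After $\poly(N)$ more moves the relators are therefore a basis of length $O(N)$. The wedge of circles spelling this basis is carried to the standard rose by $O(N)$ Stallings folds, each of them a homotopy equivalence. A spanning tree in each intermediate graph gives a basis of length $O(N)$. The elements of one such basis are words of length at most $4g$ in the next. So consecutive bases differ by $O(1)$ moves of types (1) and (2), together with $O(N)$ cancellations.
\end{proof}

Next we need an efficient way to write mapping classes. The following is the comparison between zipped word length and matrix complexity in \cite{D22}.

\begin{thm}[\textbf{Dynnikov}]\label{dynnikov}
Let $S$ be a closed orientable surface of genus at least two with one marked point, and let $\tau$ be a triangulation of $S$ with this point as its only vertex. Let $\mathcal A$ be a finite set of Dehn twists which generates the mapping class group and contains a conjugate of every Dehn twist. Then there is a constant $C$ such that every mapping class $\phi$ can be written as
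\[
\phi=T_1^{m_1}\cdots T_r^{m_r},\qquad T_j\in\mathcal A,\quad m_j\neq0,\qquad \prod_j 2|m_j|\leq \big(i(\tau,\phi\tau)+2\big)^C .
\]
\end{thm}

Triangulations need not be simplicial. A flip of an edge in a triangulated surface is realized by layering a tetrahedron on that edge.

\begin{defn}[\textbf{Chain, cost}]
Triangulate an annulus with two triangles, boundary edges $e,e'$ and spanning edges $d_0,d_1$. Flip $d_0$ to $d_2$, then $d_1$ to $d_3$, and so on. Each flip is a Dehn twist along the core. The resulting tetrahedra $\Delta_1,\dots,\Delta_m$ form a \emph{chain} of length $m$. A single tetrahedron also counts as a chain of length one. A set of tetrahedra partitioned into chains of lengths $m_1,\dots,m_r$ has \emph{cost} $\prod 2m_j$.
\end{defn}

If the cost is $Z$, there are at most $Z$ tetrahedra and at most $\log_2Z$ chains.

\begin{lem}\label{flips}
Fix a two-vertex triangulation $\tau_0$ of the hyperbolic surface $S$. There is a finite list of multicurves with the following property. If $a$ consists of essential, pairwise non-parallel curves and has length at most $N$, then $a=\phi(a_0)$ up to isotopy for some $a_0$ in the list and some homeomorphism $\phi$, and there is a sequence of flips of cost $\poly(N)$ from $\tau_0$ to $\phi(\tau_0)$. Moreover, a curve which crosses the edges of some triangulation in this sequence $L$ times has length at most $L\poly(N)$.
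\end{lem}

\begin{proof}
Let $\tau$ be as in Theorem~\ref{dynnikov}. We may assume that $a$ crosses $\tau$ only $O(N)$ times. Add boundedly many arcs to $a$, each crossing $\tau$ only $O(N)$ times, to obtain a graph which contains the marked point and cuts $S$ into disks. There are finitely many such graphs up to homeomorphism. So $a=\phi(a_0)$ with $a_0$ in a finite list and $i(\tau,\phi\tau)=O(N)$. Factor $\phi$ by Theorem~\ref{dynnikov} and forget the marked point.

For each $T\in\mathcal A$ choose an annular neighborhood of its curve with one vertex of $\tau_0$ on each boundary component. Divide it into two triangles, extend this to a triangulation $\tau_T$ with the same two vertices, and fix a sequence of flips from $\tau_0$ to $\tau_T$. Then $\tau_0$ is joined to $T^m\tau_0$ by $O(1)$ flips and one chain of length $|m|$. Concatenating translates of these sequences gives the cost bound. Every triangulation which occurs is the image of one of finitely many triangulations under a partial product of the factorization. Such a product stretches lengths by at most $\prod O(|m_j|)=\poly(N)$.
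\end{proof}

The \emph{weight} $w(P)$ of a surface $P$ in a triangulated 3-manifold is its number of intersections with the edges. A surface is \emph{octagonal} if it is normal except for exactly one octagon.

The tetrahedron $\Delta_i$ of a chain has three pairs of opposite edges, namely $\{d_{i-1},d_{i+1}\}$, $\{d_i,d_i\}$ and $\{e,e'\}$. For a normal surface, let $h_i$, $v_i$ and $u_i$ be the numbers of quadrilaterals separating these pairs, in this order. At most one of the three is nonzero. Let $p$, $q$ and $w_i$ be the weights on $e$, $e'$ and $d_i$, and put $y_i=w_i-(p+q)/2$. A triangle meets each pair of opposite edges once, and a quadrilateral meets two of the pairs twice. Therefore
\begin{equation}\label{recurrence}
y_i=u_i-v_i,\qquad y_{i-1}+y_{i+1}=2u_i-2h_i\qquad(1\leq i\leq m).
\end{equation}
Call $\Delta_i$ \emph{regular} if it contains no octagon and $h_i=v_i=0$. The tetrahedron of a chain of length one is counted as irregular. Along consecutive regular tetrahedra, \eqref{recurrence} shows that the edge weights form arithmetic progressions. The normal coordinates in a regular tetrahedron are linear functions of its edge weights, so they form arithmetic progressions too.

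\begin{lem}\label{regular}
Let $P$ be a two-sided normal or octagonal surface whose components are planar. Then each chain has at most $35$ irregular tetrahedra.
\end{lem}

\begin{proof}
It is enough to prove the bound $17$ for a chain containing no octagon. Replace $P$ by two parallel copies of itself, so that all coordinates are even.

If $y_i>0$, then $y_{i+1}-y_i=y_i-y_{i-1}$, and so $y$ remains positive from $i$ to one end of the chain. Hence the indices $i\in[1,m]$ with $y_i\leq0$ form an interval $J$, which contains all irregular indices. Let $i$ be interior to $J$. By \eqref{recurrence}, if $y_i<0$ then $y_{i-1}=y_{i+1}=0$, and if $y_i=0$ then $2h_i=-y_{i-1}-y_{i+1}$. Call $j$ a \emph{spike} if $y_j<0$ and $j\pm2\in J$. We show that there is at most one spike. Then at most $5$ indices in $J$ have $y_i<0$, and at most $12$ have $h_i>0$, which proves the bound.

At a spike with $y_j=-2k$ we have $v_j=2k$ and $h_{j\pm1}\geq k$. The edge $d_j$ has degree four: it occurs once in $\Delta_{j-1}$, twice in $\Delta_j$ and once in $\Delta_{j+1}$. In each of these four positions take the $k$ quadrilaterals nearest to $d_j$. Together they form $k$ nested annuli around $d_j$. Compressing these annuli cuts each of the quadrilaterals into two triangles and changes $y_j$ to $0$.

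Suppose that $j<j'$ are consecutive spikes, and compress at both. The new normal surface has $y_i=0$ for $j\leq i\leq j'$. For $j\leq i<j'$, exactly $p/2$ of its arcs join $d_i$ to $d_{i+1}$ in the triangle with sides $d_i,d_{i+1},e'$. So the $(p/2)$th points on $d_j,\dots,d_{j'}$, counted from the end on $e$, lie in one component. The same holds for the $(q/2)$th points counted from the other end. The outermost annulus at $j$ is a tube joining these two points of $d_j$, and similarly at $j'$. After one of these tubes is restored, the other has both ends on the same component. This contradicts planarity.
\end{proof}

Given such a surface $P$, we divide the tetrahedra into \emph{blocks}. A \emph{long block} is a maximal sequence of consecutive regular tetrahedra of a chain, each of which has two regular neighbors in that chain. Every other tetrahedron is a block by itself. By Lemma~\ref{regular} each chain contains $O(1)$ blocks. So if the cost is $Z$ and the blocks have sizes $\ell_j$, then
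\begin{equation}\label{blocks}
\prod_j2\ell_j\leq Z^{O(1)}.
\end{equation}

A nonzero nonnegative integer solution of a homogeneous linear system is \emph{fundamental} if it is not the sum of two such solutions. The next lemma adapts an estimate of Hass, Lagarias and Pippenger \cite{HLP99}.

\begin{lem}\label{hadamard}
Let $A$ be an integer matrix whose columns have $\ell^1$-norm $O(1)$. Suppose that the variables are divided into ordered groups of sizes $\ell_1,\dots,\ell_k$, and that every nonnegative solution of $Ax=0$ is an arithmetic progression on each group. Then every fundamental solution satisfies $\|x\|_1\leq\prod(2\ell_j)^{O(1)}$.
\end{lem}

\begin{proof}
On a group of size $\ell\geq2$ substitute $x_i=(\ell-i)z+(i-1)z'$ with $z,z'\geq0$. The new system has at most $2k$ variables, and the columns belonging to the $j$th group have norm $O(\ell_j^2)$. By Cramer's rule and Hadamard's inequality, each extreme ray of the solution cone contains an integer vector $x$ of norm at most $\prod(2\ell_j)^{O(1)}$. Any solution is a nonnegative combination of at most $2k$ of these vectors. For a fundamental solution no coefficient exceeds one.
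\end{proof}

Finally, a \emph{sweep-out} of $M(S;a,b)$ is a foliation by parallel copies of $S$, called \emph{levels}, of the complement of spines of the two compression bodies. We identify the levels with $S$. Let $P$ be a disjoint union of spheres and properly embedded disks. We call $P$ \emph{generic} if it is transverse to the spines and its tangencies with the levels are nondegenerate and occur at different levels. A level transverse to $P$ is \emph{trivial} if it meets $P$ only in curves which are inessential in that level.

\begin{lem}\label{levels}
Let $P$ be generic. Suppose that every curve in which $P$ meets a transverse level has length at most $L$, and that each spine has an edge whose meridian is essential and has length at most $L$. Then either $P$ has a trivial level, or there is a weak reducing pair of curves of length at most $L$.
\end{lem}

\begin{proof}
Suppose that no level is trivial. In a transverse level, choose an essential curve of intersection which is innermost on $P$ among such curves. The subdisk of $P$ which it bounds meets the level otherwise only in inessential curves. After surgery along these, we see that the chosen curve bounds a disk in one of the compression bodies.

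Choose one such curve in each interval of transverse levels. Put the two given meridians at the beginning and at the end of this list. Consecutive curves are disjoint up to isotopy, since $P$ is two-sided and only one tangency lies between them. The first curve bounds a disk on one side of $S$ and the last on the other side. So some two consecutive curves form a weak reducing pair.
\end{proof}

\section{The case when the manifold is reducible or $\partial$-reducible}\label{reducible}

In this section and the next, $S$ is the fixed hyperbolic surface of genus $h$, where $2\leq h\leq g$, and $a,b$ are nonempty multicurves of essential curves of length at most $N$. We may discard parallel copies of curves.

\begin{prop}\label{reducible prop}
If $M(S;a,b)$ is reducible or $\partial$-reducible, then there is a weak reducing pair of length $\poly(N)$.
\end{prop}

\begin{proof}
For each multicurve in the list of Lemma~\ref{flips}, fix a triangulation of the corresponding compression body which extends $\tau_0$, and fix a piecewise linear sweep-out of it. Apply Lemma~\ref{flips} to $a$ and to $b$, and place the tetrahedra of the two flip sequences between the two compression bodies. This gives a triangulation of $M(S;a,b)$ of cost $\poly(N)$.

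In a triangulated compact orientable 3-manifold which is reducible or $\partial$-reducible, some fundamental normal surface is an essential sphere, an essential disk or a projective plane \cite[Section~4.1]{M07}. Let $P$ be this surface in the first two cases and its double in the third. The double is an essential sphere, since our manifold is not $\mathbb{R}P^3$.

Divide the tetrahedra into blocks using $P$. Restrict the matching equations to the triangle coordinates and the quadrilateral types which occur in $P$. On a long block, each of the at most five coordinates of any nonnegative solution is an arithmetic progression. Lemma~\ref{hadamard} and \eqref{blocks} give $w(P)=\poly(N)$.

Now regard the layered tetrahedra as filling a product $S\times[1,2]$. An edge $e$ which is present during a time interval $J$ is spread out to the strip $e\times J$, which $P$ meets in vertical arcs. The edges present at one level form a triangulation of the flip sequence, with at most one edge removed. The curves of $P$ in this level cross them at most $w(P)$ times, so they have length $\poly(N)$ by Lemma~\ref{flips}. In the two compression bodies we take each normal disk to be a union of at most two flat triangles. Then $P$ meets each level of the fixed sweep-outs in $O(w(P))$ segments, and these curves also have length $\poly(N)$. So do the meridians of the spines. A small perturbation makes $P$ generic and preserves these bounds.

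If $P$ had a trivial level, surgery along disks in that level would produce an essential sphere or disk disjoint from it. This is impossible, because a compression body is irreducible and its negative boundary is incompressible. Lemma~\ref{levels} now completes the proof of Proposition~\ref{reducible prop}.
\end{proof}

\section{The case when the manifold is $S^3$}\label{sphere}

Here there is no essential sphere to use, and we work with all spheres of polynomial weight at once.

\begin{prop}\label{sphere prop}
If $M(S;a,b)=S^3$, then there is a weak reducing pair of length $\poly(N)$.
\end{prop}

\begin{proof}
Let $V$ and $W$ be the two handlebodies. We begin by choosing a triangulation and a sweep-out for which the weight of a surface controls its level curves, whatever the surface looks like inside the tetrahedra.

Let $K$ be a compact orientable surface with $\chi(K)=1-h$, triangulated with two vertices, both in $\partial K$. The double of $K$ bounds the handlebody $K\times I$, and we take the doubled triangulation as $\tau_0$. By Lemma~\ref{flips} there is a flip sequence of cost $\poly(N)$ from a triangulation which is such a double for $V$ to one which is such a double for $W$. After adding $O(1)$ flips we may assume that no edge survives the whole sequence. Layer the tetrahedra and fold each end surface onto a copy of $K$. The result is a two-vertex layered triangulation $\T$ of $S^3$ of cost $\poly(N)$; compare \cite{JR06}.

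As before, write $S^3=V\cup(S\times[1,2])\cup W$ and spread each edge out to a strip. A strip which ends on an edge $e$ of $K$ continues across the handlebody as $e\times I$. A regular neighborhood $H$ of the strips is a thickening of the 1-skeleton of $\T$. It consists of two 0-handles and a 1-handle $e\times D^2$ for each edge. We call the disks $\{*\}\times D^2$ \emph{cocores}.

To extend the levels $S\times\{s\}$ over $V$, collapse $K$, one triangle at a time, to a subgraph $K_0$ containing both vertices. Let $K^+$ be $K$ with a collar added, and count the part of $V$ over the collar as belonging to $H$. Choose $f\colon K^+\to[0,1]$ which is $0$ on $K_0$, is $1$ on $\partial K^+$, has no critical points off $K_0$, and whose sublevel sets follow the collapse. Outside the 0-handles, let its level curves near each edge be parallel to that edge. Write $V=\{(x,t):f(x)+t^2\leq1\}$, and use the levels of $f(x)+t^2$. Do the same in $W$. Then:
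\begin{itemize}
\item the two spines lie in the 1-skeleton;
\item every cocore is transverse to every level, and meets it in at most two arcs or in one circle;
\item every level meets the exterior of $H$ in disks.
\end{itemize}
In $V$ and in $W$ these disks form only finitely many patterns up to isotopy. Hence, if a surface meets $H$ in $w$ cocores and nothing else, its level curves have length at most $w\poly(N)$.

\begin{claim}\label{system}
There is a system $\Ss$ of disjoint, pairwise non-parallel normal spheres in $\T$, containing the vertex links, such that:
\begin{enumerate}
\item $w(\Ss)=\poly(N)$;
\item every normal sphere disjoint from $\Ss$ is normally parallel to a member of $\Ss$;
\item every piece of $S^3$ cut along $\Ss$ which has connected boundary and contains no vertex contains an octagonal sphere of weight $\poly(N)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \emph{\ref{system}}]
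Start with the vertex links and add one sphere at a time. At a given stage, call a tetrahedron \emph{fresh} if $\Ss$ has no quadrilateral in it. Let $R$ be a piece containing no vertex. It meets the faces of $\T$ in rectangles and hexagons. It meets the tetrahedra in cells between parallel normal disks, in central cells of fresh tetrahedra, and in prisms. A prism has a quadrilateral and two triangles on $\Ss$, and it has two hexagonal faces.

The segments of edges, the rectangles and the cells between parallel disks thicken to an $I$-bundle in $R$, whose horizontal boundary lies in $\partial R$. Call the rest of $R$ its \emph{guts}. The bundle is a product, since a vertical M\"obius band together with a disk in $\partial R$ would be a projective plane in $S^3$. Each component is $B\times I$ with $B$ planar, and $\partial B\neq\emptyset$ because no two spheres of $\Ss$ are parallel. There are two ways of adding a sphere.

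\smallskip
\textbf{Case (1): Some base $B$ in $R$ is not a disk.}
\smallskip

We swap disks, as in \cite{JT95}. Consider all boundary circles of the horizontal boundaries of those components whose base is not a disk. Choose one, $c$, which bounds an innermost disk $D$ in $\partial R$. Say that $c$ lies in the side $B^+$ of $B\times I$, and let $c'$ be the corresponding circle of the other side $B^-$. Let $S'$ be the component of $\partial R$ containing $B^-$, and let $D'\subset S'$ be the disk bounded by $c'$ which contains $B^-$. Either $D\cap D'=\emptyset$ or $D\subset D'$. Push both disks into $R$, pushing $D$ further, and join them along the vertical annulus between $c$ and $c'$. This gives a normal sphere $P$ with $w(P)\leq2w(\Ss)$.

Each hexagon in $R$ has three sides on $\partial R$. The sphere $P$ has no arcs parallel to the sides lying in the guts next to $c'$. It does have arcs parallel to the sides lying next to any other boundary circle of $B^-$. All these sides lie on $S'$. So $P$ is not parallel to a component of $\partial R$, and we add it to $\Ss$.

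\smallskip
\textbf{Case (2): Every base in $R$ is a disk.}
\smallskip

Now the components of the bundle are 2-handles attached to the guts. If $R$ contains no central cell, its guts are a cycle of prisms. Then every normal surface in $R$ consists of parallel copies of boundary spheres. Also $\partial R$ is disconnected, since otherwise a single 2-handle would run three times along the cycle and $\pi_1(R)$ would have order three.

If $R$ contains central cells, they are joined along hexagons, directly or through rows of prisms. They are therefore the truncated tetrahedra of a triangulation $\T_R$ of $S^3$, whose vertices correspond to the components of $\partial R$ and whose edges correspond to the 2-handles. This is the crushed triangulation of \cite{JR03}. Normal and octagonal surfaces in $\T_R$ correspond to those of $\T$ which lie in $R$, and vertex links correspond to boundary-parallel spheres.

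A surface in $\T_R$ without vertex-linking components is determined by its vector $x$ of quadrilateral and octagon coordinates. These vectors are the nonnegative integer solutions, with at most one type in each tetrahedron and at most one octagon type in all, of a linear system whose columns have bounded norm \cite{T98,B10}. At each vertex some triangle coordinate of such a surface vanishes, so the matching equations bound all its triangle coordinates by $O(\|x\|_1)$. There are at most $w(\Ss)$ segments of edges in $R$. Hence the weight of the surface in $\T$ is
\begin{equation}\label{growth}
O(\|x\|_1)\,w(\Ss).
\end{equation}

If $\T_R$ has a normal sphere which is not a vertex link, add to $\Ss$ such a sphere $P$ with $\|x\|_1$ least. Then $x$ is fundamental. Indeed, suppose that $x=x_1+x_2$, with corresponding surfaces $P_1$ and $P_2$. Their sum is $P$ together with some vertex links, so $\chi(P_1)+\chi(P_2)\geq2$. One of them then has a sphere component, contrary to minimality.

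\smallskip
By Kneser's finiteness theorem the process stops, and then (2) holds. To prove (1), divide the tetrahedra into blocks using the \emph{final} system. In a regular tetrahedron each of the two upper hexagons is joined through the guts to a lower one. So every piece containing no vertex contains a hexagon of the first tetrahedron of some block. There are therefore $O(\log N)$ spheres, and all applications of Case (1) together multiply the weight by $\poly(N)$.

Consider an application of Case (2). For any subfamily of the final system, the numbers $u_i$ form a nonnegative arithmetic progression along a long block and its two neighbors. So on the block they are all zero or all positive. It follows that the fresh tetrahedra in which the new sphere has quadrilaterals form a union of blocks. By Lemma~\ref{hadamard}, applied to the support of $x$, and by \eqref{growth}, this step multiplies the weight by at most $\prod(2\ell_j)^{O(1)}$, where the product is over these blocks only. They are never fresh again. So \eqref{blocks} gives (1).

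Let $R$ be a piece as in (3). Then $\T_R$ is a one-vertex triangulation of $S^3$ whose only normal sphere is the vertex link. By the theorem of Rubinstein and Thompson it contains an octagonal sphere; see \cite{T94} and \cite[Section~5]{JR03}. Choose one, $Q$, with $\|x\|_1$ least. Suppose that $x=x_1+x_2$, where $P_1$ contains the octagon. Then $\chi(P_2)\leq0$ by (2), so $P_1$ has a sphere component, which must contain the octagon. This contradicts minimality, so $x$ is fundamental. Now form blocks using $\Ss\cup Q$, and apply Lemma~\ref{hadamard} and \eqref{growth} as above.
\end{proof}

Let $\Lambda=\poly(N)$ be ten times the total weight of $\Ss$ and the octagonal spheres. A surface is \emph{admissible} if it is a disjoint union of spheres and meets $H$ in at most $\Lambda$ cocores and nothing else. A \emph{region} is a compact 3-dimensional submanifold of $S^3$ with admissible, possibly empty, boundary. The level curves of admissible surfaces have length $\poly(N)$. By Lemma~\ref{levels}, it is enough to find a generic admissible surface with no trivial level. Assume, for a contradiction, that there is none.

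For a region $X$ with generic boundary, choose a trivial level. Cutting it along $\partial X$ leaves exactly one non-planar component. Put $\nu(X)=1$ if that component lies in $X$, and $\nu(X)=0$ otherwise.

\begin{claim}\label{nu}
The number $\nu(X)$ does not depend on the trivial level. It is unchanged by isotopies of $\partial X$ through admissible surfaces and by compressions of $\partial X$ along disks disjoint from $H$.
\end{claim}

\begin{proof}[Proof of Claim \emph{\ref{nu}}]
Suppose that two trivial levels give different values. Take curves $\gamma,\gamma'\subset S$ which cross once. We can choose the product structure between the two levels so that $\gamma\cup\gamma'$ lies in $X$ at one end and outside $X$ at the other. The annuli $\gamma\times I$ and $\gamma'\times I$ then meet $\partial X$ in two families of closed curves. These cross at the points where the arc $(\gamma\cap\gamma')\times I$ meets $\partial X$, which is an odd number of points. This cannot happen on a union of spheres.

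Consider an isotopy $X_t$ in general position. All tangencies with levels occur outside $H$. The surface $\partial X_t$ is generic except at finitely many times, at which there is a birth or death of two tangencies or two tangencies lie in the same level. If $\partial X_{t_0}$ has a trivial level, that level remains trivial for $t$ near $t_0$, and $\nu$ is constant there. Otherwise, for $t$ near $t_0$, every trivial level lies between the two exceptional tangencies. Take such a level before $t_0$ and another after $t_0$. The subsurfaces in which they meet $X_t$ differ by an isotopy and by the addition or removal of at most two bands or disks. So the ranks of the images of their first homology groups in $H_1(S)$ differ by at most two. This rank is $2h\,\nu(X_t)$, and $h\geq2$. Hence $\nu$ does not change.

Finally let $X'$ be obtained by a compression. After an isotopy, $\partial X$ is $\partial X'$ with a thin tube attached along an arc transverse to a trivial level of $\partial X'$. The tube adds only small circles to that level, so $\nu(X)=\nu(X')$.
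\end{proof}

Thus $\nu$ is defined for all regions. It is additive over the pieces into which an admissible surface cuts $S^3$, as we see by using one trivial level for the whole surface, and $\nu(S^3)=1$. By Claim~\ref{nu} it vanishes on the following regions:
\begin{itemize}
\item a product between normally parallel spheres, which can be made so thin that a trivial level meets it in annuli;
\item the ball inside a vertex link, which can be made to meet a middle level in a disk;
\item a ball which misses the 1-skeleton or meets it in one unknotted arc, since such a ball can be moved off some level.
\end{itemize}
Pushing a surface across an edge, so as to remove two points of intersection, amounts to a compression disjoint from $H$ followed by the removal of the boundary of a ball of the last kind. Therefore $\nu(X)$ is unchanged when $\partial X$ is normalized. Normalization creates no new intersections with edges. It can be carried out in the complement of $\Ss$, and also in the complement of an octagonal sphere, since these surfaces are barriers \cite[Section~3]{JR03}.

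We show that $\nu(R)=0$ for every piece $R$ of $S^3$ cut along $\Ss$. We already know this for the two pieces containing vertices.

Suppose that $\partial R$ is disconnected. Then some segment $\sigma$ of an edge joins two different components of $\partial R$ in $R$. Otherwise each cell of $R$ would meet only one component, and adjacent cells would meet the same one. Let $X$ be a regular neighborhood in $R$ of $\sigma$ and these two components. It is obtained from two products by attaching a thin tube parallel to $\sigma$ and pushing across $\sigma$, so $\nu(X)=0$. Normalize its frontier to get a region $X'$, which still contains $\sigma$. By Claim~\ref{system}(2), the frontier of $X'$ cuts $R$ into products parallel to the boundary and one further piece. This piece contains $\sigma$, so it lies in $X'$. Hence $\nu(R)=0$.

Suppose that $\partial R$ is connected. Let $Q\subset R$ be the octagonal sphere, and let $X$ be either of the two parts into which it divides $R$. Push the boundary component $Q$ of $X$ slightly into $X$ and normalize it in the complement of $Q$. The resulting region $X'$ is bounded by parallel copies of $\partial R$. These cut $R$ into products and one further piece. That piece contains $Q$, since the products contain no octagon. As $X'$ misses $Q$, it is a union of products. So $\nu(X)=\nu(X')=0$ for both parts, and again $\nu(R)=0$.

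This contradicts $\nu(S^3)=1$, and Proposition~\ref{sphere prop} is proved.
\end{proof}

\section{From weak reducing pairs to reducing curves}\label{final}

We return to the splitting $M=V\cup_\Sigma W$. The following proposition supplies the inductive step for Theorem~\ref{main}.

\begin{prop}\label{reducing prop}
Suppose that $\Sigma$ has genus at least two and that $M$ is reducible or is $S^3$. Let $G\subset\Sigma$ be a graph of size at most $N$ which contains a diagram of the splitting. Then some reducing curve crosses $G$ only $\poly(N)$ times.
\end{prop}

\begin{proof}
We describe generalized Heegaard splittings by curves in $\Sigma$. Let $\alpha$ and $\beta$ be multicurves of essential curves which bound disks in $V$ and $W$ respectively, each of which cuts $\Sigma$ into planar pieces. A \emph{layering} is a pair of partitions
\[
\alpha=a_1\cup\dots\cup a_k,\qquad\beta=b_1\cup\dots\cup b_k,\qquad a_i\cap b_j=\emptyset\ \text{ for } i>j.
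\]
Write $a_{>i}$ for the union of the $a_j$ with $j>i$, and so on. Let the \emph{thick surface} $S_i$ be $\Sigma$ compressed along $a_{>i}\cup b_{<i}$, and let the \emph{thin surface} $F_i$ be $\Sigma$ compressed along $a_{>i}\cup b_{\leq i}$. The disks added in these compressions are called \emph{$\alpha$-scars} and \emph{$\beta$-scars}. Shrinking the scars to vertices, we regard $G$ as a graph in each of these surfaces.

By reordering handles we embed $F_0,\dots,F_k$ disjointly in $M$. The surfaces $F_0$ and $F_k$ bound balls, and the part of $M$ between $F_{i-1}$ and $F_i$ is $C(S_i,a_i)\cup C(S_i,b_i)$. For a closed surface $S$, let $c(S)$ be the sum of $2\operatorname{genus}-1$ over its components of positive genus. Compression along an essential curve lowers $c$. Put
\[
\Phi=\sum_{i=1}^k3^{c(S_i)}.
\]
We start from the given diagram, with $k=1$ and $\Phi\leq3^{2g-1}$. In each step we either find a reducing curve or lower $\Phi$. All new curves cross $G$ and one another polynomially often, and we add them to $G$. The number of steps is bounded in terms of $g$, so the size of $G$ remains $\poly(N)$.

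\smallskip
\textbf{Case (1): A sphere component of some $F_i$ contains scars of both kinds.}
\smallskip

Join its $\alpha$-scars by a tree missing the $\beta$-scars, and take the boundary of a neighborhood of the tree and the $\alpha$-scars. This curve bounds disks in $V$ and in $W$. It is essential in $\Sigma$, because the subsurfaces adjacent to it on both sides contain essential curves. So it is the required reducing curve.

From now on we assume that Case (1) does not occur.

\smallskip
\textbf{Case (2): For some $i$, one of $a_i$ and $b_i$ has no curve essential in $S_i$.}
\smallskip

Then $k>1$. If this holds for $b_k$, then $S_k$ consists of spheres and it also holds for $a_k$. Likewise, if it holds for $a_1$ then it holds for $b_1$. By symmetry we may therefore assume that it holds for $b_i$ with $i<k$.

A disk in $S_i$ bounded by a curve of $b_i$ becomes a union of sphere components of $F_i$, each containing a $\beta$-scar. So the disk contains no $\alpha$-scar. Merge the layers $i$ and $i+1$. The curves of $b_i$ still bound disks in the new thick surface, so this surface differs from $S_{i+1}$ only by sphere components. Hence $\Phi$ decreases by $3^{c(S_i)}$.

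\smallskip
\textbf{Case (3): For every $i$, both $a_i$ and $b_i$ have a curve essential in $S_i$.}
\smallskip

Suppose first that there are disjoint curves $D\subset a_i$ and $E\subset b_i$, both essential in $S_i$. Replace the layer $(a_i,b_i)$ by the two layers $(a_i-D,E)$ and $(D,b_i-E)$, in this order. The new thick surfaces are $S_i$ compressed along $D$ and $S_i$ compressed along $E$, so $\Phi$ decreases. It remains to arrange for such curves to exist.

If they do not, then for each $i$ the essential curves of $a_i$ and $b_i$ lie in a single component $S$ of $S_i$. They define a manifold $M_i=M(S;a,b)$. The part of $M$ between $F_{i-1}$ and $F_i$ consists of a punctured copy of $M_i$ and punctured products. If $k=1$, then $M_1=M$.

If $k>1$, then some $M_i$ is reducible or $\partial$-reducible. To see this, note that a sphere component of a thin surface has scars of only one kind, so it can be pushed into $V$ or $W$ and bounds a ball. Cutting along all these spheres writes $M$ as a connected sum in which at most one summand is not $S^3$. Since $\Sigma$ is connected, some component of $F_1$ has scars of both kinds, and it has positive genus. If all $M_i$ were irreducible and $\partial$-irreducible, the summand containing this component would be Haken. Then $M$ would be Haken, contrary to hypothesis.

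By Lemma~\ref{length} and Propositions~\ref{reducible prop} and~\ref{sphere prop}, some $S_i$ therefore contains disjoint essential curves $D$ and $E$ which bound disks in $C(S_i,a_i)$ and $C(S_i,b_i)$ and cross $G$ only $\poly(N)$ times. (If $S$ is a torus, then $M_i=S^2\times S^1$, and two parallel copies of a curve of $a$ will do.) Because of the scars, these curves need not bound disks in $V$ and $W$. Let $X$ be the union of the open $\beta$-scars of $S_i$, and let $Y$ be the union of its open $\alpha$-scars.

\begin{claim}\label{lift}
After an isotopy of $D\cup E$ in $S_i$, we may assume in addition that these curves miss $X\cup Y$, that $D$ bounds a disk in $C(S_i-X,a_i)$, and that $E$ bounds a disk in $C(S_i-Y,b_i)$.
\end{claim}

\begin{proof}[Proof of Claim \emph{\ref{lift}}]
By general position the curves miss the scars. The manifold $C(S_i,a_i)$ is $F_{i-1}\times I$ with 1-handles attached, whose cocores are bounded by $a_i$. Choose a disk bounded by $D$ which meets these cocores only in arcs. They cut it into disks in $F_{i-1}\times I$. The boundaries of these disks are disjoint inessential curves $\delta_j\subset F_{i-1}$, each containing an arc of $D$.

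In each component of $F_{i-1}$ choose a point $z$ outside the scars such that every $\delta_j$ in that component bounds a disk missing $z$. In a sphere, or in a component containing no $\delta_j$, any generic point will do. Otherwise take $z$ just outside an outermost $\delta_j$, next to an arc of $D$. Replace the pieces of our disk by pushed-in copies of the disks missing $z$. Now $D$ bounds a disk which misses all the arcs $z\times I$.

In the component of $S_i-a_i$ containing $z$, join $z$ to all the scars of $X$ in that component by a tree which misses $Y$ and crosses $G\cup D\cup E$ only $\poly(N)$ times. Let $U$ be a disk neighborhood of the tree and these scars. Push $D\cup E$ out of $U$, radially from $z$. Each of the $\poly(N)$ arcs of $D\cup E$ in $U$ is replaced by an arc running along $\partial U$, so the number of crossings with $G$ remains polynomial. The isotopy is supported away from $a_i$, so it extends vertically over $C(S_i,a_i)$. After we do this for each $z$, the curve $D$ bounds a disk missing $X\times I$.

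Now repeat the construction for $E$, $b_i$ and $Y$. This second isotopy is supported away from $X$, so it preserves the property of $D$.
\end{proof}

\begin{claim}\label{insert}
We can change $a_1,\dots,a_i$ so as to obtain a layering with $D\subset a_i$, in which the new curves cross $G\cup E$ only $\poly(N)$ times and each thick surface has changed only by sphere components.
\end{claim}

\begin{proof}[Proof of Claim \emph{\ref{insert}}]
Put $F=F_{i-1}-X$. The curves $a_{<i}$ appear in $F$ as a system $\Gamma$ of disjoint arcs and circles which miss the $\alpha$-scars. Suppose that $D$ meets $a_i$. An outermost arc in the disk of Claim~\ref{lift} gives a wave: a subarc $\omega$ of $D$ whose interior misses $a_i$, whose ends lie on one scar $s$ of a curve of $a_i$, and which cuts a disk $\Delta$ off $F-s$.

Every arc of $\Gamma\cap\Delta$ has both ends on $\omega$. Push these arcs across $\Delta$ so that they run along the outer side of $\omega$. This is an isotopy in $F$ relative to $\partial F$, and it may pass over $\alpha$-scars. So the new curves $a_{<i}$ bound disks in $V$ and meet $b_{<i}$ in the same points as before. Next replace the curve of $s$ by the two curves obtained from it by surgery along $\omega$. This does not change the normal closure of $a_i$ in the fundamental group of its component of $S_i-X$. So the new curves bound disks in $V$, and by Dehn's lemma $D$ still bounds a disk in $C(S_i-X,a_i)$.

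The only effect on $F_{i-1}$ is to add a sphere which contains no $\beta$-scar. The surfaces $S_j$ with $j<i$, and also $F_0$, are built from $F_{i-1}$ by attaching tubes at $\beta$-scars and compressing along curves made from $\Gamma$. They therefore change only by sphere components. In particular the new $\alpha$ still cuts $\Sigma$ into planar pieces. The surfaces $S_j$ with $j\geq i$ do not change.

This operation lowers $|D\cap a_i|$ and does not raise $|D\cap\Gamma|$. It adds at most $(|D\cap\Gamma|+2)\,|D\cap G|$ crossings with $G\cup E$. The growth is thus additive, and after $\poly(N)$ operations $D$ misses $a_i$ and all counts are still polynomial. Then $D$ bounds a disk in $F$. Push the arcs of $\Gamma$ off this disk in the same way, and add $D$ to $a_i$. Finally discard any curves which are inessential in $\Sigma$. Again only sphere components are affected.
\end{proof}

Claim~\ref{insert} does not alter $S_i$, $Y$ or $\beta$. So we may apply it a second time, with the two sides interchanged, to put $E$ into $b_i$. The curves $D$ and $E$ are disjoint, and we lower $\Phi$ as at the beginning of Case (3). This completes the proof of Proposition~\ref{reducing prop}.
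\end{proof}

\begin{proof}[Proof of Theorem~\emph{\ref{main}}]
We prove by induction on the genus that, for any graph $G\supset\alpha\cup\beta$ of size at most $N$, there are cut systems $\alpha',\beta'$ satisfying (2) which cross $G$ and one another $\poly(N)$ times. In genus one, remove the bigons by pushing $\beta$ across them. There are at most $N$ such steps, and each adds $O(N)$ crossings with $G$. If $M$ is irreducible and is not $S^3$, take parallel copies of $\alpha$ and $\beta$.

In the remaining cases Proposition~\ref{reducing prop} gives a reducing curve $\gamma$. If $\gamma$ is nonseparating, choose a curve which crosses it once and crosses $G$ only $\poly(N)$ times, and replace $\gamma$ by the boundary of a neighborhood of the two curves. So we may assume that $\gamma$ separates. Surgery along waves contained in $\gamma$, as in Claim~\ref{insert} with $k=1$, replaces $\alpha$ and $\beta$ by systems of meridians which are disjoint from $\gamma$, cut $\Sigma$ into planar pieces, and have polynomially many crossings.

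Compress $\Sigma$ along $\gamma$ and shrink the two scars to vertices. We obtain two Heegaard surfaces of smaller genus. Each carries a graph of size $\poly(N)$ which contains its part of $G$ and a diagram of its splitting. Apply the induction hypothesis to both. The resulting curves miss the two vertices, so they lie in $\Sigma$. They bound disks in $V$ and $W$, and together they form the required cut systems $\alpha'$ and $\beta'$.
\end{proof}

\end{document}
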